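\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}_{\mathbb{C}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Delocalization of eigenvectors of noisy non-Hermitian Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the eigenvectors of an $N\times N$ banded Toeplitz matrix perturbed by
$N^{-\gamma}$ times a matrix with i.i.d.\ entries. They are known to localize when
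$\gamma>1$. We prove that for every $\gamma\in(\frac12,1)$ all but $o(N)$ of them are
equidistributed, and that for Gaussian noise they converge to explicit Gaussian processes.
\end{abstract}

\tableofcontents

\section{Introduction}
Eigenvectors of mean-field random matrices resemble uniformly random unit vectors. For
Wigner matrices, Gaussianity and quantum unique ergodicity (QUE) were proved in \cite{BY}.
When a small Wigner matrix is added to a diagonal one, the eigenvectors remain Gaussian but
acquire a Cauchy variance profile \cite{Ben}. For non-Hermitian i.i.d.\ matrices, sup-norm
delocalization was shown in \cite{RV,AEK}, and Gaussianity of finitely many components in
\cite{DYYY,Osm}.

Much less is understood when small noise is added to a highly non-normal matrix. The
standard example is a banded Toeplitz matrix. Fix a nonconstant trigonometric polynomial
$p(\theta)=\sum_{|k|\le b}p_ke^{ik\theta}$ and set
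\[
M=P_N+N^{-\gamma}Q,\qquad P_N=(p_{k-j})_{j,k=1}^N .
\]
The entries of $Q$ are independent copies of a real or complex random variable $q$ with
$\E q=0$, $\E|q|^2=1$ and all moments finite. For $\gamma>\frac12$ the noise has vanishing
norm. Nevertheless it moves the eigenvalues to the curve $\Gamma=p(\mathbb{R})$, see
\cite{DH,BPZ,SV}. The eigenvectors were studied by Basak, Vogel and Zeitouni \cite{BVZ}.
Under assumptions on $p$ and an anti-concentration bound on $q$, they proved that for
$\gamma>1$ most eigenvectors localize on sets of size of order $N/\log N$. They left open the
range $\gamma\in(\frac12,1)$, where simulations indicate delocalization. To our knowledge
it has remained open, even for a Jordan block with Gaussian noise.

We prove delocalization in this whole range, for every $p$ and every $q$ as above. The
transition therefore takes place at $\gamma=1$. A vector spread over $N/\log N$ sites
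has sup-norm $N^{-1/2+o(1)}$, so the usual sup-norm bounds cannot distinguish the two phases.
We prove QUE instead.

Our starting point is the idea of Dubova, Yang, Yau and Yin \cite{DYYY}, which builds on
\cite{MO}. Under Gaussian noise, the law of an eigenvector is an explicit spherical measure
multiplied by an expected determinant, and its statistics can be computed by tilting that
measure. For other noise, eigenvectors are read off from the resolvent of the Hermitization
and transferred by comparison. Their implementation relies on local laws for i.i.d.\ matrices
and on a noise variance of at least $N^{-1/3}$ per row. Here the deterministic part has
exponentially small singular values, and the variance per row can be almost $N^{-1}$. We
proceed in three steps.
\begin{enumerate}
\item We determine the scale $t=N^{1-2\gamma}$ and the covariance of the spherical measure
from the resolvent of $P_N$.
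\item For Gaussian noise, we bound the spherical integral and the determinant separately.
This gives QUE for \emph{all} vectors that $M-z$ shrinks by a factor slightly smaller than $t$.
\item We transfer this operator norm bound to general noise.
\end{enumerate}
The second step is the main new point. It allows the comparison to take place just below the
scale $t$, far above the microscopic scale $N^{-1}$. No optimal local law and no matching
of higher moments is then needed.

We need some notation to state the results. Throughout the paper $\gamma\in(\frac12,1)$ and
\[
\sigma=N^{-\gamma},\qquad t=N\sigma^2,\qquad n=Nt=t^2/\sigma^2,\qquad
\eps=\tfrac1{40}\min\{2\gamma-1,\,2-2\gamma\}.
\]
Thus $t\le N^{-40\eps}$ and $n\ge N^{40\eps}$. Since $\Gamma$ lies in a real algebraic curve,
there is a nonempty finite set $\mathcal{E}\subset\Gamma$, containing the critical values of
$p$, off which $\Gamma$ is an analytic submanifold. Let $\mathbf{n}(y)$ be a continuous unit
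normal on $\Gamma\setminus\mathcal{E}$, and put
\[
\beta(y)=\sum_{\theta\in p^{-1}(y)}\frac1{|p'(\theta)|},\qquad d_*(y)=\frac{t\beta(y)}2 ,
\]
with $\theta$ taken modulo $2\pi$. Note that $\int_\Gamma\beta\,|\dd y|=2\pi$. For
$\tau\in(0,1)$ we define $\Gamma_\tau=\{y\in\Gamma:\operatorname{dist}(y,\mathcal{E})\ge\tau\}$
and the \emph{bulk}
\[
\cD_\tau=\{y+d\,\mathbf{n}(y):\ y\in\Gamma_\tau,\ |d|\le(1-\tau)d_*(y)\}.
\]
For $z\in\cD_\tau$ and large $N$ there is a unique $\omega_z>0$ such that
\[
\Sigma_z=\sigma^2\left[(P_N-z)^*(P_N-z)+\omega_z^2\right]^{-1}
\]
has trace one. It satisfies $\omega_z^2=(1+o(1))(d_*^2-d^2)$, see Proposition
\ref{prop:toeplitz}. Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $\tau\in(0,1)$ and $D>0$, and let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $M$.
\begin{enumerate}
\item[(i)] In probability,
$N^{-1}\#\{j:\lambda_j\in\cD_\tau\}\to\frac{1-\tau}{2\pi}\int_{\Gamma_\tau}\beta\,|\dd y|$.
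This limit tends to $1$ as $\tau\to0$.
\item[(ii)] Let $B$ be deterministic with $\|B\|\le1$. For $N$ large, with probability at
least $1-N^{-D}$, every eigenvalue $\lambda\in\cD_\tau$ and every unit vector $u$ with
$Mu=\lambda u$ satisfy
\begin{equation}\label{eq:que}
\left|u^*Bu-\tr\Sigma_\lambda B\right|\le N^{-\eps/7},\qquad
\max_{I}\Big|\sum_{a\in I}|u_a|^2-\frac{|I|}N\Big|\le N^{-\eps/7}.
\end{equation}
The maximum is over all intervals $I\subset\{1,\dots,N\}$.
\end{enumerate}
\end{theorem}

The proof of (i) shows that the eigenvalues fill the strip $|d|<d_*$ uniformly. Left
eigenvectors are covered by applying the theorem to $M^*$.

For Gaussian noise we can identify the law of an eigenvector. Give each unit eigenvector an
independent uniform phase. Let $\pp_z$ be its law conditionally on the eigenvalue being $z$,
in the version given by Lemma \ref{lem:schur}. Put $\ell_a=\min\{a,N+1-a\}$.

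\begin{theorem}\label{thm:gauss}
Suppose that $q$ is a standard complex Gaussian. Fix $\tau\in(0,1)$, $D>0$ and $k\ge1$.
\begin{enumerate}
\item[(i)] Let $z=z(N)\in\cD_\tau$, and let $T=T(N)$ be deterministic $k\times N$ matrices with
$T\Sigma_zT^*\to\Sigma_\infty$. Under $\pp_z$, the vector $Tu$ converges in distribution to
$\cN(0,\Sigma_\infty)$.
\item[(ii)] For $N$ large, with probability at least $1-N^{-D}$, every unit eigenvector with
eigenvalue in $\cD_\tau$ satisfies
$|u_a|^2\le C\frac{\log N}{N}\big(1+\frac1{t\ell_a}\big)$ for all $a$.
\end{enumerate}
\end{theorem}

The covariance is explicit. If $j,j'=O(t^{-1})$, then for all but $o(N)$ values of $a$,
\begin{equation}\label{eq:cov}
N(\Sigma_z)_{a+j,a+j'}=\sum_{\theta\in p^{-1}(y)}\frac{e^{i(j-j')\theta}}{\beta|p'(\theta)|}
\exp\Big\{-\frac{t\beta|j-j'|}{2|p'(\theta)|}\Big\}+o(1).
\end{equation}
So when $y$ has a single preimage $\theta$, the sequence $\sqrt N u_{a+j}$ is asymptotically the
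plane wave $e^{ij\theta}$ times a stationary complex Ornstein--Uhlenbeck process, in the sense
of finite-dimensional distributions. The correlation length is $2|p'(\theta)|^2N^{2\gamma-1}$,
which reaches the size of the system at $\gamma=1$. We do not treat $\gamma=1$ itself, and we
prove Theorem \ref{thm:gauss} only for Gaussian noise. The exponent in \eqref{eq:que} is not
optimized.

The first step is carried out in Section \ref{sec:green}. The second step occupies Sections
\ref{sec:gauss}--\ref{sec:propproof}, and Theorem \ref{thm:gauss} is proved in Section
\ref{sec:law}. Section \ref{sec:comparison} contains the third step. There we use the
interpolation of \cite{KY} and compare high Schatten moments, in the spirit of \cite{BvH}.
The location of the eigenvalues follows from Girko's formula \cite{Gir}. The strip is the
one predicted by the Brown measure of a normal plus a circular element \cite{BCC}.

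\subsection{Notation}
We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ for the operator, Frobenius and trace
norms. The law $\cN(0,\Sigma)$ has density proportional to $e^{-v^*\Sigma^{-1}v}$, and $g$
is a standard complex Gaussian variable. The unit sphere of $\C^N$ is $\mathbb{S}$.
Constants $c,C>0$ may depend on $p,q,\gamma,\tau$ and on fixed exponents, but not on $N$ or
$z\in\cD_\tau$. We always take $N$ large.

\section{Gaussian noise}\label{sec:gauss}
Fix $z\in\cD_\tau$ and write $A=P_N-z$ and $X=M-z=A+\sigma Q$. For $s>0$ let
\[
H(s)=(A^*A+s^2)^{-1},\qquad \tilde H(s)=(AA^*+s^2)^{-1}.
\]
We abbreviate $\omega=\omega_z$, $H=H(\omega)$, $\tilde H=\tilde H(\omega)$ and
$\Sigma=\Sigma_z=\sigma^2H$. Until Section \ref{sec:mainproof} we use only the following
properties of $A$. They are verified in Proposition \ref{prop:toeplitz}.

\paragraph{A1:} We have $ct\le\omega\le Ct$ and $\sigma^2\tr H^2\ge ct^{-2}$. Moreover,
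$\sigma^2\tr H(s)\le Ct/s$ for $s\ge\omega$.
\paragraph{A2:} We have $\|H-\tilde H\|_1\le Ct^{-2}$.
\paragraph{A3:} For all $s>0$ and all $a$, we have
$H(s)_{aa}+\tilde H(s)_{aa}\le C(s^{-1}+s^{-2}\ell_a^{-1})$.

\medskip
By A1 and the definition of $\omega$,
\begin{equation}\label{eq:Sigma}
\tr\Sigma=1,\qquad \|\Sigma\|\le C/n,\qquad c/n\le\tr\Sigma^2\le C/n .
\end{equation}
Now set
\[
\eta=tN^{-\eps},\qquad \Pi=\eta^2(X^*X+\eta^2)^{-1},\qquad L(s)=\log\det(X^*X+s^2).
\]
Then $\eta\ge\sigma$, and $N\eta=nN^{-\eps}\ge N^{39\eps}$. The matrix $\Pi$ is a smoothed
projection onto the approximate kernel of $X$. Since $\log(1+3x)\ge x$ on $[0,1]$,
\begin{equation}\label{eq:wegner}
\tr\Pi\le L(2\eta)-L(\eta).
\end{equation}
The log-determinants will be compared with
\[
\cU=\cU(z)=\log\det(A^*A+\omega^2)-\omega^2/\sigma^2 .
\]
The main result for Gaussian noise is the following operator norm bound.

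\begin{prop}\label{prop:gauss}
Let $q$ be a standard complex Gaussian. Let $B$ be deterministic and Hermitian, with
$\|B\|\le2$ and $\tr\Sigma B=0$. Then
$\pp\big(\|\Pi B\Pi\|\ge N^{-\eps/5}\big)\le Ce^{-N\eta}$.
\end{prop}

\section{Change of variables}\label{sec:change}
We first compute the expected determinant. The duality \eqref{eq:dual} is known for
Gaussian noise, see e.g.\ \cite{Gre}. We include a proof that covers every $q$.

\begin{lemma}\label{lem:det}
For every square matrix $A$, every $s\ge0$ and every $q$ with mean zero and variance one,
\begin{equation}\label{eq:dual}
\E\det(X^*X+s^2)=\E\det\left(A^*A+|s+\sigma g|^2\right).
\end{equation}
Under A1, we have $\E e^{L(s)}\le e^{\cU+CN\eta}$ for $s\le2\eta$.
\end{lemma}

\begin{proof}
Let $e_m(X)$ be the sum of the squared moduli of the $m\times m$ minors of $X$. By
Cauchy--Binet, $\det(X^*X+s^2)=\sum_m s^{2(N-m)}e_m(X)$. Expand each minor of $A+\sigma Q$
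into products of a minor of $Q$ and the complementary minor of $A$. Distinct minors of $Q$
are orthogonal in $L^2(\pp)$, and a $j\times j$ minor has second moment $j!$. So the
coefficient of $e_m(A)$ on the left of \eqref{eq:dual} is
\[
\sum_j\binom{N-m}{j}^2j!\,\sigma^{2j}s^{2(N-m-j)}=\E|s+\sigma g|^{2(N-m)} .
\]
This proves \eqref{eq:dual}.

The function $\psi(x)=\log\det(A^*A+x)-x/\sigma^2$ is concave, with
$\psi'(x)=\tr H(\sqrt x)-\sigma^{-2}$. Its maximum is $\cU$, attained at $x=\omega^2$. By A1,
$\psi'(x)\le-\frac12\sigma^{-2}$ for $x\ge Ct^2$. From \eqref{eq:dual},
\[
\E e^{L(s)}\le\int_\C\exp\left\{\psi(|\zeta|^2)+4\eta|\zeta|/\sigma^2\right\}
\frac{\dd^2\zeta}{\pi\sigma^2}.
\]
Take $C_1$ large. For $|\zeta|\ge C_1t$ the exponent is at most $\cU-|\zeta|^2/(4\sigma^2)$,
so this region contributes at most $4e^{\cU}$. The remaining disc contributes at most
$C_1^2n\,e^{\cU+4C_1N\eta}$, because $\eta t/\sigma^2=N\eta$. Finally, $\log n\le N\eta$.
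\end{proof}

Next we turn to the spherical integral. Define the Gaussian measures
\[
\nu=\cN(0,\Sigma),\qquad \nu_X=\cN\left(0,(X^*X+\eta^2)^{-1}\right).
\]
The second one is random. A \emph{cone} is a Borel subset of $\C^N$ invariant under
multiplication by positive numbers.

\begin{lemma}\label{lem:annealed}
Let $q$ be a standard complex Gaussian. For every deterministic cone $S$,
\[
\E\left[e^{-L(\eta)}\nu_X(S)\right]\le2e^{-\cU}\nu(S).
\]
\end{lemma}

\begin{proof}
We have $e^{-L(\eta)}\nu_X(S)=\pi^{-N}\int_Se^{-\|Xu\|^2-\eta^2\|u\|^2}\dd u$. For fixed $u$,
the vector $Xu$ is Gaussian with mean $Au$ and covariance $\sigma^2\|u\|^2$. Hence
\[
\E e^{-\|Xu\|^2}=\alpha^{-N}e^{-\|Au\|^2/\alpha},\qquad \alpha=1+\sigma^2\|u\|^2 .
\]
Substitute $v=u/\sqrt\alpha$. This maps $S$ onto $S\cap\{\sigma\|v\|<1\}$, and in polar
coordinates one finds $\dd u=\alpha^{N+1}\dd v$. The expectation therefore equals
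\[
\pi^{-N}\int_{S\cap\{\sigma\|v\|<1\}}\alpha\,e^{-\eta^2(\alpha-1)/\sigma^2}\,e^{-\|Av\|^2}\dd v .
\]
Since $\eta\ge\sigma$ and $\alpha\ge1$, the factor $\alpha e^{-\eta^2(\alpha-1)/\sigma^2}$ is
at most $2$. On the domain of integration, $1\le e^{\omega^2/\sigma^2-\omega^2\|v\|^2}$.
Insert this factor and extend the integral to $S$. As $S$ is a cone, it has the same
measure under $\cN(0,H)$ and under $\nu$.
\end{proof}

Finally, we recall the exact formula behind \cite{DYYY}. Let $\mu$ be the probability measure
on $\mathbb{S}$ with density proportional to $e^{-\|Au\|^2/\sigma^2}$, or equivalently to
$e^{-u^*\Sigma^{-1}u}$. Let $A_u$ be the compression of $A$ to $u^\perp$.

\begin{lemma}\label{lem:schur}
Let $q$ be a standard complex Gaussian. There is a probability density $\varrho$ on $\C$ such that
$\E\sum_j\varphi(\lambda_j,u_j)=N\int\varrho(z)\,\E_z\varphi(z,u)\,\dd^2z$ for all measurable
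$\varphi\ge0$, where
\begin{equation}\label{eq:palm}
\dd\pp_z\propto\mathcal{K}(u)\,\dd\mu(u),\qquad
\mathcal{K}(u)=\int_0^\infty e^{-x/\sigma^2}\det(A_u^*A_u+x)\,\dd x .
\end{equation}
\end{lemma}

\begin{proof}
In an orthonormal basis that starts with an eigenvector $u$, write
$M=\left(\begin{smallmatrix}z&w^*\\0&M'\end{smallmatrix}\right)$. The Jacobian of this partial
Schur decomposition is a constant times $|\det(M'-z)|^2$, see \cite[Lemma 3.1]{MO}. In the
Gaussian density of $M$, the first column contributes $e^{-\|Au\|^2/\sigma^2}$, and $w$
integrates to a constant. The integral over $M'$ gives $\E|\det(A_u+\sigma Q')|^2$, with $Q'$
Gaussian of size $N-1$. Now use \eqref{eq:dual} with $s=0$.
\end{proof}

\section{Proof of Proposition \ref{prop:gauss}}\label{sec:propproof}
Put $\xi=N^{-\eps/5}$ and consider the cone $S=\{v:|v^*Bv|\ge\xi\|v\|^2/4\}$. We first show
that $\nu(S)$ is small. Under $\nu$ we have $v^*Bv=\sum_ib_i|g_i|^2$, with $g_i$ independent
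copies of $g$ and $b_i$ the eigenvalues of $\Sigma^{1/2}B\Sigma^{1/2}$. By
\eqref{eq:Sigma}, $\sum b_i=0$, $\max|b_i|\le C/n$ and $\sum b_i^2\le C/n$. Bernstein's
inequality, applied to $v^*Bv$ and to $\|v\|^2$, gives
\begin{equation}\label{eq:nuS}
\nu(S)\le Ce^{-c\xi^2n}.
\end{equation}

By Lemmas \ref{lem:det} and \ref{lem:annealed} and Markov's inequality, the following three
bounds hold outside an event of probability $Ce^{-N\eta}$:
\[
L(2\eta)\le\cU+CN\eta,\qquad e^{-L(\eta)}\le e^{-\cU+N\eta},\qquad
e^{-L(\eta)}\nu_X(S)\le e^{-\cU+N\eta}\nu(S).
\]
Together with \eqref{eq:wegner} and $L(\eta)\le L(2\eta)$, they imply
\begin{equation}\label{eq:domination}
\tr\Pi\le C_0N\eta,\qquad \nu_X(S)\le e^{C_0N\eta}\nu(S).
\end{equation}
We claim that \eqref{eq:domination} forces $\|\Pi B\Pi\|<\xi$.

Suppose not. Choose a unit vector $x$ such that $u=\Pi x$ satisfies $|u^*Bu|\ge\xi$. Then
\[
\|u\|\le1,\qquad u^*(X^*X+\eta^2)u=\eta^2x^*\Pi x\le\eta^2 .
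\]
Let $R_0^2=C_0N/\eta$, so that $\int\|v\|^2\dd\nu_X=\eta^{-2}\tr\Pi\le R_0^2$. The ball
$K=\{\|v\|\le2R_0\}$ therefore has $\nu_X(K)\ge\frac34$. Put $R=32R_0/\xi$. Every $v\in Ru+K$
satisfies
\[
|v^*Bv|\ge R^2\xi-8RR_0-8R_0^2\ge R^2\xi/2,\qquad \|v\|^2\le2R^2 .
\]
Hence $Ru+K\subset S$. Shift the Gaussian density by $Ru$. Since $K=-K$, Jensen's inequality
removes the linear term in the exponent, and we get
\[
\nu_X(S)\ge e^{-R^2u^*(X^*X+\eta^2)u}\,\nu_X(K)\ge\tfrac34e^{-CN\eta/\xi^2}.
\]
With \eqref{eq:nuS} and \eqref{eq:domination}, this gives $\xi^2n\le CN\eta/\xi^2$, that is,
$N^{-4\eps/5}\le CN^{-\eps}$. This is false for large $N$. \qed

\section{Proof of Theorem \ref{thm:gauss}}\label{sec:law}
We compute the moment generating function of a quadratic form under $\mu$ by tilting, as in
\cite{DYYY}. We then show that the weight $\mathcal{K}$ in \eqref{eq:palm} is asymptotically
constant.

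\begin{lemma}\label{lem:tilt}
Let $B$ be Hermitian with $\|\Sigma^{1/2}B\Sigma^{1/2}\|\le\frac12$. Then
\[
\int e^{u^*Bu}\dd\mu=\frac{r_B}{\det(1-\Sigma B)}
\]
with $r_B\le C$. If $B$ has bounded rank, then $r_B=1+o(1)$.
\end{lemma}

\begin{proof}
Let $\Sigma_B=(\Sigma^{-1}-B)^{-1}$, so that $\frac23\Sigma\le\Sigma_B\le2\Sigma$. Let $f_B$ be
the density of $\|v\|^2$ under $\cN(0,\Sigma_B)$. In polar coordinates, $f_B(1)$ equals
$(\det\Sigma_B)^{-1}\int_{\mathbb{S}}e^{-u^*\Sigma_B^{-1}u}\dd u$ up to a factor depending only
on $N$. So the formula holds with $r_B=f_B(1)/f_0(1)$.

We have $\|v\|^2=\sum c_i|g_i|^2$, where $c_i$ are the eigenvalues of $\Sigma_B$. By
\eqref{eq:Sigma}, the variance $\varsigma_B^2=\sum c_i^2$ is comparable to $1/n$, and
$m=\varsigma_B^2/\max c_i^2\ge cn$. The characteristic function of
$(\|v\|^2-\tr\Sigma_B)/\varsigma_B$ converges pointwise to $e^{-x^2/2}$. By concavity of the
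logarithm, its modulus is at most $(1+x^2/m)^{-m/2}\le(1+x^2/2)^{-1}$. Fourier inversion gives
\[
\sqrt{2\pi}\,\varsigma_Bf_B(1)=\exp\left\{-(1-\tr\Sigma_B)^2/(2\varsigma_B^2)\right\}+o(1).
\]
Since $\tr\Sigma=1$, we obtain $r_B\le C$. If $B$ has bounded rank, then $\Sigma_B-\Sigma$ has
bounded rank and norm $O(1/n)$. Thus $\tr\Sigma_B=1+O(1/n)$ and
$\varsigma_B^2=\varsigma_0^2+O(n^{-2})$, so that $r_B\to1$.
\end{proof}

Apply the lemma to $\pm\sqrt nB_0$, where $B_0$ is Hermitian and $\|B_0\|\le C$. Since
$-\log\det(1\mp\sqrt n\,\Sigma B_0)=\pm\sqrt n\tr\Sigma B_0+O(1)$, we find that
\begin{equation}\label{eq:conc}
u^*B_0u-\tr\Sigma B_0\to0\quad\text{in $\mu$-probability.}
\end{equation}
By linearity, this holds for all $B_0$ of bounded norm.

\begin{lemma}\label{lem:weight}
The density $\dd\pp_z/\dd\mu$ is bounded by $C$ and tends to $1$ in $L^1(\mu)$.
\end{lemma}

\begin{proof}
Let $\xi=n^{-1/4}$ and $J=[(1-\xi)\omega^2,(1+\xi)\omega^2]$. The function
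$\psi_u(x)=\log\det(A_u^*A_u+x)-x/\sigma^2$ is concave. As $A_u\oplus0$ is a perturbation of
$A$ of rank at most two,
\[
\psi_u'(x)=\tr H(\sqrt x)-\sigma^{-2}+O(1/x).
\]
By A1, it follows that $\psi_u'\ge c\xi/\sigma^2$ for $x\le(1-\xi/2)\omega^2$, and
$\psi_u'\le-c\xi/\sigma^2$ for $x\ge(1+\xi/2)\omega^2$. Comparing the integrand at points a
distance $\xi\omega^2/2$ apart, we see that $J^c$ carries a fraction at most $2e^{-c\xi^2n}$ of
the integral $\mathcal{K}(u)$. This is uniform in $u$.

Apply Jacobi's complementary minor identity to
$\left(\begin{smallmatrix}-is&A\\A^*&-is\end{smallmatrix}\right)$, removing the direction $u$
from both blocks. This gives $\det(A_u^*A_u+s^2)=\det(A^*A+s^2)\,V_s(u)$, where
\[
V_s(u)=s^2\,(u^*H(s)u)(u^*\tilde H(s)u)+|u^*AH(s)u|^2 .
\]
For $s^2\in J$, the matrices $s^2H(s)$, $s^2\tilde H(s)$ and $sAH(s)$ have norm at most one.
They differ from their values at $s=\omega$ by $O(\xi)$. Therefore
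\[
\mathcal{K}(u)=\mathcal{K}_0\left(t^2V_\omega(u)+o(1)\right),\qquad t^2V_\omega(u)\le C,
\]
uniformly in $u$, with $\mathcal{K}_0$ independent of $u$. By \eqref{eq:conc},
$t^2V_\omega(u)$ is within $o(1)$, in $\mu$-probability, of a deterministic number that is at
least $t^2\omega^2\tr(\Sigma H)\tr(\Sigma\tilde H)$. By A1, $\tr\Sigma H\ge ct^{-2}$. By A2 and
\eqref{eq:Sigma}, $\tr\Sigma\tilde H=\tr\Sigma H+O(t^{-2}/n)$. So that number is at least $c$,
and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Take $B=T^*\Theta T$ in Lemma \ref{lem:tilt}, with $\Theta$ a small Hermitian $k\times k$
matrix. Then
\[
\int e^{(Tu)^*\Theta(Tu)}\dd\mu\to\det(1-\Sigma_\infty\Theta)^{-1}.
\]
The limit is the moment generating function of $ZZ^*$ for $Z\sim\cN(0,\Sigma_\infty)$. Hence
$(Tu)(Tu)^*$ converges in distribution to $ZZ^*$ under $\mu$. The laws of $Tu$ and $Z$ are both
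invariant under a global phase, so $Tu$ converges to $Z$. Lemma \ref{lem:weight} transfers this
to $\pp_z$, which proves (i).

For (ii), take $B=\mathbf{e}_a\mathbf{e}_a^*/(2\Sigma_{aa})$. Lemmas \ref{lem:tilt} and
\ref{lem:weight} give $\pp_z(|u_a|^2>x\Sigma_{aa})\le Ce^{-x/2}$. By A3,
$\Sigma_{aa}\le CN^{-1}(1+(t\ell_a)^{-1})$. Take $x=2(D+3)\log N$, sum over $a$, and use Lemma
\ref{lem:schur} to sum over the eigenvalues.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:comparison}
From now on $q$ is general. The theorem will follow from the next result.

\begin{prop}\label{prop:general}
Fix $z\in\cD_\tau$ and $D>0$, and let $B$ be as in Proposition \ref{prop:gauss}. Then
\begin{align}
\pp\big(\|\Pi B\Pi\|\ge N^{-\eps/6}\big)&\le N^{-D},\label{eq:general1}\\
\E|L(\eta)-\cU|+\E\tr\Pi&\le CN\eta.\label{eq:general2}
\end{align}
\end{prop}

\subsection{Proof of Proposition \ref{prop:general}}
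For $\alpha\in[0,1]$, let $Q^\alpha$ have i.i.d.\ entries with law
$\alpha\operatorname{Law}(q)+(1-\alpha)\operatorname{Law}(g)$. All bounds below are uniform in
$\alpha$. Define the $2N\times2N$ matrices
\[
\cH_0=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\quad
W=\sigma\begin{pmatrix}0&Q^\alpha\\(Q^\alpha)^*&0\end{pmatrix},\quad
G(s)=(\cH_0+W-is)^{-1},\quad G=G(\eta).
\]
For $b\le N$ we write $\hat b=N+b$. The entries of $G$ near the corners can be large, so we
work with weights. Put
\[
\omega_1=tN^{\eps},\qquad
\Lambda=(\cH_0^2+\omega_1^2)^{-1/4}=\tilde H(\omega_1)^{1/4}\oplus H(\omega_1)^{1/4},\qquad
w_x=\|\Lambda\mathbf{e}_x\| .
\]
We have $H(\omega_1)^{1/2}=\frac2\pi\int_0^\infty H(\sqrt{\omega_1^2+s^2})\,\dd s$, and likewise
for $\tilde H$. Using A3 for $s\le1$ and the trivial bound for $s>1$, we get
$w_a^2+w_{\hat a}^2\le C(\log N+(t\ell_a)^{-1})$. Consequently,
\begin{equation}\label{eq:weights}
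\|\Lambda\|^2\le\omega_1^{-1},\quad \tr\Lambda^2\le CN\log N,\quad \sigma^2\tr\Lambda^4\le2,\quad
\kappa:=\sigma^2\sum_xw_x^4\le N^{-39\eps}.
\end{equation}
The third bound holds because $\omega_1\ge\omega$, and the last because
$\kappa\le C(t\log^2N+n^{-1})$. For a matrix $R$ we write $\hat R=\Lambda^{-1}R\Lambda^{-1}$. Then
\begin{equation}\label{eq:entries}
|R_{xy}|\le w_xw_y\|\hat R\|,\qquad \sigma\|R\|_F\le\sqrt2\,\|\hat R\| .
\end{equation}

\begin{lemma}\label{lem:apriori}
For every $D>0$ there is an event $\Omega$ of probability at least $1-N^{-D}$ on which
$\max|Q^\alpha_{ab}|\le N^\eps$ and $\|\hat G\|\le10N^{2\eps}$. On $\Omega$, the latter bound
remains true if any one entry of $Q^\alpha$ is replaced by a number of modulus at most $N^\eps$.
\end{lemma}

\begin{proof}
We use the matrix Bernstein inequality \cite{Tro}. For independent centered Hermitian
$m\times m$ matrices with $\|Z_i\|\le R$ and $\|\sum\E Z_i^2\|\le v$, it states that
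$\pp(\|\sum Z_i\|\ge x)\le2m\exp\{-x^2/(2v+2Rx/3)\}$.

Truncate the entries of $Q^\alpha$ at $N^\eps$ and recenter them. As all moments are finite,
the probability that the truncation has an effect and the shift of the means are both
smaller than any power of $N$. Write $\Lambda W\Lambda$ as a sum over the entries. Since
$\Lambda$ is block diagonal, we may take
\[
v=\sigma^2\|\Lambda\|^2\tr\Lambda^2\le CN^{-\eps}\log N,\qquad
R=2\sigma N^\eps/\omega_1=2n^{-1/2}.
\]
So we can let $\Omega$ be the event that $\max|Q_{ab}^\alpha|\le N^\eps$ and
$\|\Lambda W\Lambda\|\le\frac14$. After the replacement of one entry we still have
$\|\Lambda W\Lambda\|\le\frac12$.

The matrix $\Lambda(\cH_0-i\omega_1)\Lambda$ is unitary. Hence $G_1=G(\omega_1)$ satisfies
$\|\hat G_1\|\le2$. The resolvent identity
\[
G=G_1+i(\eta-\omega_1)G_1^2-(\eta-\omega_1)^2G_1GG_1,
\]
with $\|G\|\le\eta^{-1}$ and \eqref{eq:weights}, gives $\|\hat G\|\le6+4\omega_1/\eta$.
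\end{proof}

Let $\partial_{ab}$ be the holomorphic derivative in the entry $Q_{ab}$. Let
$|\nabla^j_{ab}F|$ be the largest modulus of a derivative of order $j$ in
$(Q_{ab},\overline{Q}_{ab})$. We write $Q^{ab\to\zeta}$ for $Q^\alpha$ with that entry replaced
by $\zeta$.

\begin{lemma}\label{lem:expansion}
Let $F$ be a real function of $Q$ whose derivatives of orders one to four are bounded by a
fixed power of $N$. Then for every $D>0$,
\begin{equation}\label{eq:expansion}
\Big|\frac{\dd}{\dd\alpha}\E F(Q^\alpha)\Big|\le C\,\E\bigg[\Big|\sum_{a,b}\partial_{ab}^2F\Big|
+\sum_{a,b}|\nabla_{ab}^3F|+\sum_{a,b}\sup_{|\zeta|\le N^\eps}|\nabla^4_{ab}F(Q^{ab\to\zeta})|\bigg]+N^{-D}.
\end{equation}
\end{lemma}

\begin{proof}
Put $f_{ab}(\zeta)=\E F(Q^{ab\to\zeta})$. The derivative in $\alpha$ equals
$\sum_{a,b}(\E f_{ab}(q)-\E f_{ab}(g))$. Let
$m_{ab}=\sup_{|\zeta|\le N^\eps}|\nabla^4f_{ab}(\zeta)|+N^{-D-3}$, and expand $f_{ab}$ at zero.
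The means and variances of $q$ and $g$ agree, and their tails beyond $N^\eps$ are negligible.
So
\[
\E f_{ab}(q)-\E f_{ab}(g)=\operatorname{Re}\left[\E q^2\,\partial^2f_{ab}(0)\right]
+O\left(|\nabla^3f_{ab}(0)|+m_{ab}\right).
\]
Since $\E Q^\alpha_{ab}=0$, another Taylor expansion shows that each second or third
derivative of $f_{ab}$ at zero equals the expectation of the same derivative of $F$ at
$Q^\alpha$, up to $O(m_{ab})$. Now sum over $a$ and $b$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:general1}]
Let $\mathbf{\Pi}=\frac{\eta}{2i}(G-G^*)$. It is a block diagonal contraction whose lower block
is $\Pi$. Put $Y=\mathbf{\Pi}(0\oplus B)\mathbf{\Pi}$, so that $\|Y\|=\|\Pi B\Pi\|\le2$. We
apply Lemma \ref{lem:expansion} to $F=\tr Y^{2r}$ with a fixed integer $r\ge3$. Since $D$ is
arbitrary, it suffices to bound the integrand in \eqref{eq:expansion} on $\Omega$.

By the product rule, a derivative of $F$ of order $j\le4$ is a sum of boundedly many terms,
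each a constant times
\begin{equation}\label{eq:term}
\sigma^j\tr(\Delta_1R_1\cdots\Delta_jR_j),\qquad
\Delta_i\in\{\mathbf{e}_a\mathbf{e}_{\hat b}^*,\ \mathbf{e}_{\hat b}\mathbf{e}_a^*\}.
\end{equation}
The matrices $R_i$ do not depend on $(a,b)$. Each of them is either $G^\#$ or
$\eta\,G^\#T'Y^{m_i}T''G^\#$. Here every $G^\#$ is $G$ or $G^*$, and $T',T''$ are products of
at most two factors $\mathbf{\Pi}$ or $0\oplus B$. In the first case set $m_i=0$. At most four
copies of $Y$ are differentiated, so $\sum m_i\ge2r-4$. By Lemma \ref{lem:apriori} and
$\eta\|\Lambda\|^2\le N^{-2\eps}$, in both cases
\begin{equation}\label{eq:factor}
\hat R_i=K_iY^{m_i}K_i',\qquad \|K_i\|\,\|K_i'\|\le CN^{2\eps}.
\end{equation}

\emph{Second order.} For $\partial_{ab}^2$, the term \eqref{eq:term} is
$\sigma^2(R_1)_{\hat ba}(R_2)_{\hat ba}$. Its sum over $a,b$ is $\sigma^2\tr(R_1'R_2'^{\,T})$,
where $R_i'$ is the lower left block of $R_i$. Taking a block or a transpose does not increase
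Schatten norms. H\"older's inequality with exponents $(m_1+m_2)/m_i$ and \eqref{eq:factor}
therefore bound the sum by
\[
C\sigma^2\omega_1^{-2}N^{4\eps}\tr|Y|^{m_1+m_2}\le Cn^{-1}N^{4\eps}\tr|Y|^{2r-4}.
\]

\emph{Third order.} The trace in \eqref{eq:term} is a product of three entries of the $R_i$.
Among their six indices, three equal $a$ and three equal $\hat b$. So one entry, say of $R_1$,
has the indices $a$ and $\hat b$, and the other two carry the total weight $w_a^2w_{\hat b}^2$.
By \eqref{eq:entries} and Cauchy--Schwarz in $(a,b)$, the sum of the moduli is at most
\[
\sigma^3\Big(\sum_xw_x^4\Big)\|R_1\|_F\|\hat R_2\|\|\hat R_3\|\le C\kappa N^{6\eps}\|Y\|^{2r-4}.
\]

\emph{Fourth order.} Replacing one entry by $\zeta$ changes $\mathbf{\Pi}$, and hence $Y$, by
$O(\sigma N^\eps/\eta)=o(N^{-\eps})$ in norm. The bound \eqref{eq:factor} remains valid. By
\eqref{eq:entries}, each term is at most
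$C\sigma^4w_a^4w_{\hat b}^4N^{8\eps}(\|Y\|+N^{-\eps})^{2r-4}$. The sum is at most
$C\kappa^2N^{8\eps}(\|Y\|+N^{-\eps})^{2r-4}$.

The three prefactors are all $O(N^{-4\eps})$. Since
$N^{-4\eps}x^{2r-4}\le x^{2r}+N^{-2r\eps}$ for $x\ge0$, we conclude that
\[
\Big|\frac{\dd}{\dd\alpha}\E F(Q^\alpha)\Big|\le C\left(\E F(Q^\alpha)+N^{1-2r\eps}\right).
\]
By Proposition \ref{prop:gauss}, $\E F(Q^0)\le CN^{1-2r\eps/5}$. Gronwall's inequality gives
the same bound for $Q^1$. Markov's inequality with $r$ large proves \eqref{eq:general1}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:general2}]
Take $F=L(\eta)=\log|\det(\cH_0+W-i\eta)|$. Its derivatives are again of the form
\eqref{eq:term}, now with every $R_i$ equal to $G$ or $G^*$. On $\Omega$, the second order sum
is at most $C\sigma^2\|G\|_F^2\le CN^{4\eps}$ by \eqref{eq:entries}. The third and fourth order
sums are $o(1)$, as above. So $\E L(\eta)$ changes by $O(N^{4\eps})$ between $\alpha=0$ and
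$\alpha=1$.

At $\alpha=0$, Lemma \ref{lem:annealed} with $S=\C^N$ and Jensen's inequality give
$\E L(\eta)\ge\cU-\log2$. Thus $\E L(\eta)\ge\cU-N\eta$ for general $q$. In the other direction,
Lemma \ref{lem:det} holds for every $q$ and yields $\E(L(s)-\cU-CN\eta)_+\le1$ for
$s\le2\eta$. These two bounds and \eqref{eq:wegner} prove \eqref{eq:general2}.
\end{proof}

\subsection{Eigenvectors}\label{sec:mainproof}
We prove Theorem \ref{thm:main}(ii). We may assume that $B$ is Hermitian, at the cost of a
factor $2$. Take an $N^{-3}$-net of $\cD_\tau$ with $O(N^6)$ points. At each point $z$ of the
net, apply \eqref{eq:general1} to $B_z=B-\tr(\Sigma_zB)$, and take a union bound.

Let $Mu=\lambda u$ with $\lambda\in\cD_\tau$ and $\|u\|=1$. Choose $z$ in the net with
$|z-\lambda|\le N^{-3}$. Then $\|Xu\|\le N^{-3}$, and
\[
\|u-\Pi u\|=\|(X^*X+\eta^2)^{-1}X^*Xu\|\le\|Xu\|/\eta\le N^{-2}.
\]
Hence $|u^*B_zu|\le N^{-\eps/6}+CN^{-2}$. Proposition \ref{prop:toeplitz}(b) lets us replace
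$\Sigma_z$ by $\Sigma_\lambda$. This proves the first bound in \eqref{eq:que}, with
$CN^{-\eps/6}$ on the right. The second follows by a union bound over the coordinate
projections of the at most $N^2$ intervals, together with Proposition
\ref{prop:toeplitz}(c). \qed

\subsection{Eigenvalues}
We prove Theorem \ref{thm:main}(i). We use the following bound of Tao and Vu
\cite[Theorem 2.1]{TV}. If $q$ has nonzero finite variance, then for any $C,D>0$ there is
$D'$ such that, for large $N$ and all deterministic $A'$ with $\|A'\|\le N^C$, the smallest
singular value of $A'+Q$ exceeds $N^{-D'}$ with probability at least $1-N^{-D}$.

Write $L_z=\log|\det(M-z)|^2$. By this bound, for each $z\in\cD_\tau$ there is an event
$\Omega_z$ of probability at least $1-N^{-20}$ on which all singular values $s$ of $X$ exceed
$N^{-C}$. On this event, $\log(1+\eta^2/s^2)\le C\log N\cdot\eta^2/(s^2+\eta^2)$. Therefore
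$0\le L(\eta)-L_z\le C\log N\tr\Pi$, and \eqref{eq:general2} gives
\[
\E\,\mathbf{1}_{\Omega_z}|L_z-\cU(z)|\le CN\eta\log N .
\]
The function $\log|z|$ is locally square integrable, so
$\E\int_{\cD_\tau}(L_z-\cU)^2\dd^2z\le N^3$. By Cauchy--Schwarz, the complements of the events
$\Omega_z$ contribute a negligible amount after integration in $z$. Since $\cD_\tau$ has area
$O(t)$,
\begin{equation}\label{eq:L1}
\E\int_{\cD_\tau}|L_z-\cU(z)|\,\dd^2z\le CtN\eta\log N=o(Nt^2).
\end{equation}

Let $f_0$ be smooth and compactly supported in
$\mathcal{R}=\{(y,x):y\in\Gamma\setminus\mathcal{E},\ |x|<\beta(y)/2\}$. Define
$f(y+tx\,\mathbf{n}(y))=f_0(y,x)$. Then $f$ is supported in $\cD_{\tau'}$ for some fixed $\tau'$,
and
\[
\Delta f=t^{-2}\partial_x^2f_0+O(t^{-1}),\qquad \dd^2z=t(1+O(t))\,|\dd y|\,\dd x .
\]
We combine Girko's formula $\sum_jf(\lambda_j)=\frac1{4\pi}\int\Delta f\,L_z\,\dd^2z$ with
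\eqref{eq:L1} and Proposition \ref{prop:toeplitz}(d), both for $\tau'$. Up to an error that tends
to zero in $L^1(\pp)$,
\[
\frac1N\sum_jf(\lambda_j)=\int_0^{2\pi}f(p(\theta))\frac{\dd\theta}{2\pi}
+\frac1{4\pi}\iint\partial_x^2f_0\,\Big(\frac\beta2-|x|\Big)^2|\dd y|\,\dd x .
\]
The first term equals $\frac1{2\pi}\int\beta f_0(y,0)|\dd y|$. In the second, we integrate by
parts and use $\partial_x^2(\beta/2-|x|)^2=2-2\beta\delta_0$. The contribution of $\delta_0$
cancels the first term, and we are left with
\[
\frac1N\sum_jf(\lambda_j)\to\frac1{2\pi}\iint f_0\,|\dd y|\,\dd x .
\]
In the coordinates $(y,x)$, the set $\cD_\tau$ is a fixed compact subset of $\mathcal{R}$ whose
boundary has measure zero. Approximating its indicator function from above and below proves
(i). \qed

\section{Green's function estimates}\label{sec:green}
This section collects the deterministic estimates on $P_N$. Let
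$z=y+d\,\mathbf{n}(y)\in\cD_\tau$. For $s>0$ and $m\in\mathbb{Z}$, set
\[
h_m(s)=\int_0^{2\pi}\frac{e^{im\theta}}{|p(\theta)-z|^2+s^2}\frac{\dd\theta}{2\pi},\qquad
\rho=\sqrt{d^2+s^2}.
\]

\begin{lemma}\label{lem:symbol}
We have $h_0(s)\le C/s$ for all $s>0$. If $s=O(t)$, then uniformly in $m$,
\begin{equation}\label{eq:hm}
h_m(s)=\sum_{\theta\in p^{-1}(y)}\frac{e^{im\theta}e^{-|m|\rho/|p'(\theta)|}}{2|p'(\theta)|\rho}
+O\Big(\frac{t^{1/4}}\rho\Big).
\end{equation}
\end{lemma}

\begin{proof}
Over $\Gamma\setminus\mathcal{E}$ the map $p$ is a finite covering, and all estimates below are
uniform on the compact set $\Gamma_\tau$. Let $p(\theta_0)=y$. Since $p'(\theta_0)$ is
orthogonal to $\mathbf{n}(y)$, for small $\phi$ we have
\[
|p(\theta_0+\phi)-z|^2=\left(|p'(\theta_0)|^2\phi^2+d^2\right)(1+O(|\phi|)).
\]
Away from $p^{-1}(y)$, the function $|p-z|$ is bounded below. So
$|p(\theta)-z|\ge c\operatorname{dist}(\theta,p^{-1}(y))$ for all $\theta$, which gives the
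first claim. For the second, the points at distance more than $t^{1/4}$ from $p^{-1}(y)$
contribute $O(t^{-1/2})$. On the remaining intervals we use the expansion, extend the integral
in $\phi$ to $\mathbb{R}$ at a cost $O(t^{-1/4})$, and evaluate the Fourier transform of the
Cauchy density.
\end{proof}

\begin{prop}\label{prop:toeplitz}
For $z\in\cD_\tau$, the number $\omega_z$ exists and is unique. Properties A1--A3 and formula
\eqref{eq:cov} hold. Moreover:
\begin{enumerate}
\item[(a)] $\omega_z^2=(d_*^2-d^2)(1+O(N^{-10\eps}))$;
\item[(b)] $\|\Sigma_z-\Sigma_\lambda\|_1\le CN^{-10\eps}$ for $\lambda\in\cD_\tau$ with
$|z-\lambda|\le N^{-3}$;
\item[(c)] $\sum_a|(\Sigma_z)_{aa}-N^{-1}|\le C/n$;
\item[(d)] $N^{-1}\cU(z)=\int_0^{2\pi}\log|p(\theta)-z|^2\frac{\dd\theta}{2\pi}+t^{-1}(d_*-|d|)^2+o(t)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A_\circ$ be the circulant matrix with symbol $p-z$, and let
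$H_\circ(s)=(A_\circ^*A_\circ+s^2)^{-1}$. The matrix $A_\circ$ is normal, and $A-A_\circ$ has
rank at most $2b$. Hence
\begin{equation}\label{eq:rank}
\|H(s)-H_\circ(s)\|_1+\|\tilde H(s)-H_\circ(s)\|_1\le Cs^{-2}.
\end{equation}
The entry $H_\circ(s)_{jj'}$ is the $N$-point Riemann sum for $h_{j-j'}(s)$. Its error is at
most $N^{-1}$ times the total variation of the integrand. As $|p-z|^2$ has boundedly many
intervals of monotonicity,
\begin{equation}\label{eq:riemann}
|H_\circ(s)_{jj'}-h_{j-j'}(s)|\le CN^{-1}\left(s^{-2}+|j-j'|s^{-1}\right).
\end{equation}
In particular, $\sigma^2\tr H(s)=th_0(s)+O(\sigma^2/s^2)$. For $s$ comparable to $t$,
\eqref{eq:hm} turns this into
\[
\sigma^2\tr H(s)=\frac{d_*}{\sqrt{d^2+s^2}}+O(N^{-10\eps}).
\]
The left side is continuous and strictly decreasing in $s$, and $|d|\le(1-\tau)d_*$. This gives
the existence and uniqueness of $\omega=\omega_z$, as well as (a). It also gives
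\[
c\le\sigma^2\tr H(\omega)-\sigma^2\tr H(2\omega)\le3\omega^2\sigma^2\tr H^2 .
\]
Together with $h_0(s)\le C/s$, this proves A1.

Property A2 follows from \eqref{eq:rank}. So does (c), because $H_\circ$ has a constant
diagonal and $\tr\Sigma_z=1$. For (b), part (a) shows that
$\omega_\lambda/\omega_z=1+O(N^{-10\eps})$. The matrices $(P_N-z)^*(P_N-z)$ and
$(P_N-\lambda)^*(P_N-\lambda)$ differ by $O(N^{-3})=O(N^{-1}\omega_z^2)$. So the quadratic forms
of $\Sigma_z$ and $\Sigma_\lambda$ agree up to a factor $1+O(N^{-10\eps})$, which implies (b).

For \eqref{eq:cov}, note that $N\Sigma_z=tH$. By \eqref{eq:rank}, the average over $a$ of
$t|(H-H_\circ(\omega))_{a+j,a+j'}|$ is $O(1/n)$. Now apply \eqref{eq:riemann} and
\eqref{eq:hm} with $s=\omega$, for which $\rho=(1+o(1))t\beta/2$.

We turn to A3. Let $P$ be the operator $(p_{k-j})_{j,k\in\mathbb{Z}}$ on $\ell^2(\mathbb{Z})$.
The cutoff $\chi_j=(1-|j-a|/\ell_a)_+$ is supported in $\{1,\dots,N\}$ and satisfies
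$\|[P,\chi]\|\le C/\ell_a$. For $v\in\C^N$, extended by zero, we have
$(P-z)\chi v=\chi Av+[P,\chi]v$. Put $s_1=s+\ell_a^{-1}$. Cauchy--Schwarz in Fourier space gives
\[
|v_a|^2\le h_0(s_1)\left(\|(P-z)\chi v\|^2+s_1^2\|\chi v\|^2\right)
\le\frac{C}{s_1}\left(\|Av\|^2+s_1^2\|v\|^2\right)\le\frac{Cs_1}{s^2}\,v^*H(s)^{-1}v .
\]
The choice $v=H(s)\mathbf{e}_a$ yields $H(s)_{aa}\le Cs_1/s^2$. The same argument for $A^*$
bounds $\tilde H(s)_{aa}$.

Finally we prove (d). Let $\Phi(s)=\int_0^{2\pi}\log(|p-z|^2+s^2)\frac{\dd\theta}{2\pi}$.
Interlacing of singular values and the total variation bound for Riemann sums give
$\log\det(A^*A+\omega^2)=N\Phi(\omega)+O(\log N)$. By \eqref{eq:hm} and (a),
\[
\Phi(\omega)-\Phi(0)=\int_0^\omega2s\,h_0(s)\,\dd s=\beta(d_*-|d|)+o(t),\qquad
\frac{\omega^2}{N\sigma^2}=\frac{d_*^2-d^2}{t}+o(t).
\]
Since $\beta=2d_*/t$, the difference of the two right sides is $t^{-1}(d_*-|d|)^2+o(t)$.
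\end{proof}

\end{document}
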